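\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\im}{Im}
\newcommand{\vv}{\mathfrak v}
\newcommand{\zz}{\mathfrak z}
\newcommand{\kk}{\mathfrak k}
\newcommand{\cc}{\mathfrak c}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Harmonic manifolds of even dimension]{Classification of harmonic manifolds of even dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that a complete simply connected harmonic manifold of even dimension $n\neq14,16,24$ is Euclidean, symmetric of rank one, or a Damek--Ricci space. The same holds for $n\equiv1\pmod 8$, $n\neq25$. No homogeneity, curvature sign or compact quotient is assumed.
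\end{abstract}
\maketitle

\section{\bf Introduction}

A Riemannian manifold is harmonic if its volume density in geodesic polar coordinates is a function $\theta(r)$ of the radius alone. In this paper harmonic manifolds are complete and simply connected. Lichnerowicz conjectured that they are flat or symmetric of rank one. This is true in dimension at most $5$ [15][12], and Szab\'o [14] settled the compact case:

\begin{theorem}
A compact simply connected harmonic manifold is symmetric of rank one.
\end{theorem}

Damek and Ricci [5] found noncompact counterexamples, which are solvable groups built from Clifford modules. We count the noncompact symmetric spaces of rank one among the Damek--Ricci spaces. Heber [6] showed that there are no further homogeneous examples:

\begin{theorem}
A noncompact homogeneous harmonic manifold is Euclidean or, up to scaling, a Damek--Ricci space.
\end{theorem}

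It remains to decide whether every harmonic manifold is homogeneous; see [2, \S4.5] and [8, Question (C)]. Ramachandran and Ranjan [13] proved this when $\theta$ is the density of real hyperbolic space, and for the complex and quaternionic hyperbolic densities when the metric is K\"ahler or quaternion-K\"ahler. We answer the question in all but three even dimensions.

\begin{theorem}
Suppose that $n$ is even or $n\equiv1\pmod8$, and that $n\neq14,16,24,25$. Then every harmonic manifold $M^n$ is Euclidean, symmetric of rank one or, up to scaling, a Damek--Ricci space.
\end{theorem}

\begin{remark}
We do not settle the four listed dimensions, or the dimensions $n\geq7$ with $n\equiv3,5,7\pmod8$.
\end{remark}

Theorem 3 is deduced from a statement valid in every dimension.

\begin{theorem}
Let $M^n$ be a noncompact, nonflat harmonic manifold. After scaling, $\theta(r)=\sinh^{n-1}r\cosh^kr$, where $k\geq1$ and $m=n-1-k\geq0$ is the dimension of a module over the Clifford algebra with $k$ generators. If $m=0$, or $k\in\{1,3\}$, or $k\geq5$ and $m\geq4k-4$, then $M$ is a Damek--Ricci space.
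\end{theorem}

Our method comes from Liu's local volume comparison theorem [10]. Liu expands the volume density in a power series and looks at the first order at which the metric leaves the model. That order contributes a definite quadratic form at twice the order, and invariance reduces the linear terms there to a few traces. We apply this scheme at infinity, where $M$ turns out to approach a Damek--Ricci space. In the decisive step one trace is computed in two ways, and the two quadratic forms agree only if the deviation vanishes.

Section 2 states two propositions. The first provides the expansion at infinity and is proved in sections 3 and 4. The second is the rigidity statement. It is proved in section 5 for symmetric models and in sections 6--8 for the others. Section 9 deduces the theorems, and section 10 lists the harmonic manifolds of dimension $32$.

\section{\bf Basic set up}

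Let $M^n$ be harmonic, noncompact and nonflat. We use the following facts from [3, Ch.~6] and [8]. The manifold is Einstein, analytic and without conjugate points. Its Busemann functions are analytic with a common constant Laplacian $h$. The density is an exponential polynomial [12], and $\theta(-r)=(-1)^{n-1}\theta(r)$.

For a unit vector $v$ put $K_v=-R(\cdot,v)v$ on $v^\perp$, and let $K'_v$ be its covariant derivative along the geodesic. By Ledger's formulas [3, Ch.~6], $\theta$ determines $\tr K$, $\tr K^2$ and $32\tr K^3+9|K'|^2$. For the density in theorem 4 this says
\begin{equation}\label{led}
\tr K=m+4k,\quad \tr K^2=m+16k,\quad |K'|^2=\tfrac{32}9\tr (K-1)^2(4-K).
\end{equation}

A Damek--Ricci algebra is $\mathfrak s=\mathbb RA\oplus\vv\oplus\zz$, with $\dim\vv=m$ and an orthonormal basis $Z_1,\dots,Z_k$ of $\zz$. On $\vv$ there are skew maps $J_Z$, linear in $Z\in\zz$, with $J_Z^2=-|Z|^2$. Write $J_\alpha=J_{Z_\alpha}$ and $\omega_\alpha(x,y)=\la J_\alpha x,y\ra$. The map $\Lambda=\operatorname{ad}A$ has eigenvalue $\lambda_X=0,1,2$ on the three summands. The only other bracket is $[x,y]=2\sum\omega_\alpha(x,y)Z_\alpha$ on $\vv$.

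Put $Z_0=A$, $\gamma_0=I$ and $\gamma_\alpha=J_\alpha$. The connection of the left invariant metric is given by $\Gamma_A=0$ and
\begin{equation}\label{gam}
\begin{gathered}
\Gamma_xZ_a=-\gamma_ax,\qquad \Gamma_xy=\textstyle\sum_{a=0}^k\la\gamma_ax,y\ra Z_a,\\
\Gamma_Zx=-J_Zx,\qquad\Gamma_ZA=-2Z,\qquad\Gamma_ZZ'=2\la Z,Z'\ra A .
\end{gathered}
\end{equation}
For a unit vector $v=sA+V$ with $V\in\vv$, the model operator $K^0_v$ equals $4$ on $\{sZ+J_ZV\}$ and $1$ on the orthogonal complement.

\begin{prop}
After scaling, the following hold.

(a) $\theta=\sinh^{n-1}r\cosh^kr$ with $k\geq1$.

(b) $K\leq4$, and $\la K'e,y\ra^2\leq48\la(4-K)e,e\ra\la Ly,y\ra$ for all $e,y$. Here $L$ is a universal polynomial in $K,K',K''$. It equals $(4-K)/3$ if $K$ is parallel with eigenvalues $1,4$.

(c) Some open subset of $M$ has coordinates $(\rho,\xi)\in(0,\rho_0)\times U$ and an orthonormal frame
$$A=\rho\partial_\rho,\qquad e_a=\textstyle\sum_b(\delta_{ab}+O(\rho^{1/q}))\rho^{\lambda_b}X_b,$$
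where $q\in\mathbb N$, $A$ is geodesic and $X_b$ is an analytic frame on $U$. The coefficients and the structure functions are analytic in $(\rho^{1/q},\xi)$. At $\rho=0$ the structure functions are those of a fixed Damek--Ricci algebra with $\dim\zz=k$.
\end{prop}

\begin{prop}
Let $m>0$ and $n\geq6$. If $k\in\{1,3\}$, or if $k\geq5$ and $m\geq4k-4$, then $M$ is homogeneous.
\end{prop}

The next lemma, which assumes proposition 1, will be used repeatedly.

\begin{lemma}
Write $K_v=K^0+\delta$, where $K^0$ equals $4$ on a $k$-dimensional subspace $\mathcal E$ and $1$ on $\mathcal E^\perp$. Then the diagonal blocks of $\delta$ satisfy
$$\delta|_{\mathcal E}\leq0,\qquad\tr\delta|_{\mathcal E}=-\tfrac16|\delta|^2,\qquad|K'_v|^2=16\,|\delta|_{\mathcal E^\perp}|^2+O(|\delta|^3).$$
\end{lemma}
\begin{proof}
The first statement follows from $K\leq4$. By \eqref{led}, $\tr\delta=0$ and $2\tr K^0\delta=-|\delta|^2$, which gives the second. For the third, expand $\tr K^3$ using $(K^0)^2=5K^0-4$.
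\end{proof}

\section{\bf The proof of proposition 1: Part I}

This section proves (a) and (b). A Busemann function puts the metric in the form $dt^2+g_t$, and every geodesic is a $t$-line for some choice. Take coordinates $\xi$ on the horosphere with $\det g_0=1$, and set $W(t,\xi)=\int_0^tg_s^{-1}ds$.

Along a $t$-line, $g_t=Y^TY$ for a Jacobi tensor $Y$ with $\det Y=e^{ht}$. The Jacobi tensor vanishing at $s$ with derivative $I$ is $Y(t)(W(t)-W(s))Y(s)^T$. Hence
\begin{equation}\label{det}
\det(W(t)-W(s))=e^{-h(t+s)}\theta(t-s).
\end{equation}
Let $2is_0$ be the first zero of $\theta$ on the positive imaginary axis, with $s_0=\infty$ if there is none.

\begin{lemma}
$W(\cdot,\xi)$ extends holomorphically to $|\im t|<s_0$, with $\im W>0$ for $\im t>0$.
\end{lemma}
\begin{proof}
We use Calabi's continuation argument [4]. Just above the real axis $\im W>0$. There put $Z=(W-i)(W+i)^{-1}$ and
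$$\Psi=\det(W+i)^{-1}(1,Z,\operatorname{Sym}^2Z,\dots).$$
This is a holomorphic map to a Hilbert space, and $\la\Psi(t),\Psi(s)\ra=\det(-2i(W(t)-W(\bar s)))^{-1}$.

By \eqref{det}, this kernel is holomorphic in $(t,\bar s)$ near the diagonal of the strip $0<\im t<s_0$. Its diagonal Taylor coefficients are the squared norms of those of $\Psi$. So $\Psi$ continues along every path in the strip, and its first two components continue $W$ meromorphically. Off the poles $\det\im W\neq0$, hence $\im W>0$. This inequality excludes poles.
\end{proof}

If $s_0=\infty$, then $W$ is affine, $\theta=r^{n-1}$, and $M$ is flat by Ledger's formulas. So we may scale the metric to have $s_0=\pi/4$. By lemma 2, the only zero of $\theta$ in $|\im r|<\pi/2$ is $0$.

\begin{lemma}
For $\xi$ in some open set, each entry of $W$ satisfies a nontrivial polynomial equation. Its coefficients are analytic in $\xi$ and polynomial in finitely many functions $e^{-ht}\theta(t-s_i)$.
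\end{lemma}
\begin{proof}
Consider, for real symmetric $X$, the equations
$$\det(X-W(s,\xi))=e^{-h(t+s)}\theta(t-s),\qquad s\in\mathbb R.$$
Since $W'>0$, the order of vanishing of the left side at $s=t$ is $\dim\ker(X-W(t,\xi))$. So $X=W(t,\xi)$ is the only solution.

These polynomials in $X$ span a finite dimensional space. Near a point $(t,\xi)$ where its dimension is maximal, finitely many fixed $s_i$ suffice. Thus $W(t,\xi)$ is a semialgebraic function of the $W(s_i,\xi)$ and the $e^{-ht}\theta(t-s_i)$. The resulting equation holds on an open set, hence for all $t$.
\end{proof}

Take these equations without multiple factors, and consider their leading coefficients and discriminants. For generic real $\xi_0$ we see that $W$ continues holomorphically in $(t,\xi)$, with $\xi$ near $\xi_0$, along every path in the $t$-plane that avoids a discrete set.

The next lemma is a complex version of the symmetry about focal points used in [14].

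\begin{lemma}
If $\theta(r_0)=0$ and $\im r_0=\pi/2$, then $\theta(r_0+u)=\pm\theta(r_0-u)$.
\end{lemma}
\begin{proof}
Write $r_0=t_+-t_-$ with $\im t_\pm=\pm\pi/4$, and join $t_-$ to $t_+$ through the strip. We can do this avoiding the discrete set. Along the path, $dt^2+(\partial_tW)^{-1}$ is a holomorphic metric. By analytic continuation, the Jacobi determinant along each complex geodesic near $\{\xi=\xi_0\}$ is given by $\theta$.

Consider a nearby real geodesic with its own $W$. Both $\im W(t_+)$ and $-\im W(t_-)$ are nonnegative. So the kernel of $W(t_+)-W(t_-)$ is spanned by real vectors, all killed by $\im W(t_+)$. By the Hopf lemma, $\operatorname{Re}W'(t_+)$ is negative definite on these vectors. Therefore $W'(t_+)$ is nondegenerate on the kernel, whose dimension must be the order $\mu$ of the zero $r_0$. This dimension persists for nearby complex geodesics by analytic continuation.

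Now take base point $(t_-,\xi_0)$. The map $v\mapsto\exp(r_0v)$ on unit vectors near $\partial_t$ has constant corank $\mu$. Its image $\Sigma$ has codimension $\mu+1$. The normal space is spanned by the velocity and by the vectors $Y(t_+)W'(t_+)e$ with $e$ in the kernel. The latter have Gram matrix $W'(t_+)$, so the normal space is nondegenerate. By counting dimensions, the velocities fill an open subset of the unit normal bundle.

The normal exponential map of $\Sigma$ has polar density $u^\mu j(u\nu)$, with $j$ holomorphic near the zero section and $j(0)=1$. For $\nu$ in our open set, $j(u\nu)$ is a constant multiple of $u^{-\mu}\theta(r_0+u)$. So it is independent of $\nu$. The complex unit sphere of dimension $\mu\geq1$ is connected, so we may replace $\nu$ by $-\nu$.
\end{proof}

The reflections at $0$ and $i\pi/2$ give $\theta(r+i\pi)=\pm\theta(r)$. A second zero on $\im r=\pi/2$ would give a real period, which is impossible. So the zeros are $i\pi\mathbb Z$, of order $n-1$, and $i\pi/2+i\pi\mathbb Z$, of some order $k\geq1$. The quotient $\theta/(\sinh^{n-1}\cosh^k)$ is even, zero free and of order at most one. Hence it equals $1$. This proves (a), and $h=m+2k$.

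For (b), normalize $Y(0)=I$. The Jacobi equation gives
$$W^{-1}=t^{-1}+\text{const}+\tfrac13Kt+\tfrac1{12}K't^2+\cdots.$$
The variable $z=\tanh2t$ maps $0<\im t<\pi/4$ onto the upper half plane, and
$$-W^{-1}=-\frac2z+\text{const}+\frac{4-K}6z-\frac{K'}{48}z^2+\frac L8z^3+\cdots,$$
which defines $L$. This function has positive imaginary part. By the Nevanlinna representation, the coefficients $c_j$ of $z^j$ satisfy $\left(\begin{smallmatrix}c_1&c_2\\c_2&c_3\end{smallmatrix}\right)\geq0$. This gives both inequalities; the first is the curvature bound of Lempert and Sz\H{o}ke [9]. The stated value of $L$ is read from $\coth t$ and $2\coth2t$.

\section{\bf The proof of proposition 1: Part II}

By \eqref{det} and monotonicity, $W(+\infty)$ is finite. Put $x=e^{2t}$ and $G=(W(+\infty)-W)^{-1}$. Then $\det G=2^hx^h$ and
\begin{equation}\label{G}
\det(I-G(y)^{-1}G(x))=(1-x/y)^{n-1}(1+x/y)^k .
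\end{equation}
As a function of $x^2$, $G$ has positive imaginary part on the upper half plane and is positive on $(0,\infty)$. By the Nevanlinna representation, $G(x)/x^2$ decreases to a limit $G_\infty\geq0$.

\begin{claim}
$G_\infty$ has rank $k$.
\end{claim}
\begin{proof}
Let $f(x,y)=(y/x)^2\bigl(\tr G(y)^{-1}G(x)-mx/y\bigr)$. This is bounded for $x\geq y/2$, since $G$ increases and $G/x^2$ decreases.

Let $x\leq y/2$. The inequality $\det(I-X)\leq e^{-\tr X}$ for $0\leq X\leq I$ and \eqref{G} give $\tr G(y)^{-1}G(x)=O(x/y)$. Expanding \eqref{G} then shows that $f$ is bounded here too.

So the functions $f(\cdot,y)$ form a bounded subset of a finite dimensional space of bounded functions. Their convergence as $x\to\infty$ is therefore uniform in $y$. Since $f(y,y)=k$,
$$k=\lim_{y\to\infty}\tr\bigl((G(y)/y^2)^{-1}G_\infty\bigr).$$
The right side is the rank of $G_\infty$, because $G/y^2$ decreases to $G_\infty$.
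\end{proof}

The trace estimate also gives $G(x)\geq cx$ for large $x$. Together with $G\geq x^2G_\infty$ and $\det G=2^hx^{m+2k}$, this shows that $G$ is comparable to $x$ on $\ker G_\infty$. Since $0\leq G-x^2G_\infty=o(x^2)$, the block of $G$ between $\ker G_\infty$ and a complement is $o(x^{3/2})$.

Put $\rho=e^{-t}$. By (a), the equations in lemma 3 are polynomial in $\rho$. Near $(0,\xi_0)$, for generic $\xi_0$, their discriminants and leading coefficients are powers of $\rho$ times units. So $W$ and $G$ are convergent Laurent series in some $\rho^{1/q}$, with coefficients analytic in $\xi$.

Choose an analytic frame $X_b$ whose first $m$ vectors span $\ker G_\infty$. Give these the weight $\lambda_b=1$ and the others the weight $2$. In the frame $\rho^{\lambda_b}X_b$, the matrix of $G$ is analytic, and at $\rho=0$ it is positive and block diagonal. The same holds for $g_t=(-\partial_tG^{-1})^{-1}$. Normalizing $X_b$ and applying Gram--Schmidt gives the frame in (c).

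Its structure functions are analytic. At $\rho=0$ they have the form described in section 2, with skew maps $J_Z(\xi)$. For unit $Z$, \eqref{gam} shows that the limit of $K_Z$ is $4$ on $(\mathbb RA\oplus\zz)\cap Z^\perp$ and $2+J_Z^2$ on $\vv$. The first two equations of \eqref{led} force $J_Z^2=-1$. Clifford modules are rigid, so after shrinking $U$ an analytic rotation makes the $J_\alpha$ constant. \qed

\section{\bf The proof of proposition 2: Part I}

Suppose that the model in (c) is $\mathbb CH^l$ or $\mathbb HH^l$. Let $J_\alpha$ denote here its $k$ complex structures on $\mathbb R^n$. We reverse the sign of all curvature tensors, so that the model tensor $R_0$ is that of projective space. Its Einstein constant is $\lambda=m+4k$.

\begin{claim}
A curvature tensor of $M$ sufficiently near $R_0$ lies in the orbit $O(n)R_0$.
\end{claim}
\begin{proof}
Otherwise there is a sequence $R=R_0+\epsilon\delta$ with $\epsilon\to0$, $|\delta|=1$, and $\delta$ Ricci flat and normal to the orbit. We may assume that $\delta$ converges, and we write $\delta$ also for the limit. By lemma 1 the limit vanishes on every complex or quaternionic line. We compute $\mathcal D=\lim\epsilon^{-2}|\nabla R|^2$ in two ways.

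Let $\mathbb E$ be the mean over a standard Gaussian vector $v$. Then $\mathbb E|K'_v|^2=3|\nabla R|^2$ and $\mathbb E|\delta(\cdot,v)v|^2=\frac32|\delta|^2$; see [1]. Lemma 1 gives
\begin{equation}\label{D1}
\mathcal D=8(n+4)-\tfrac{32}3\textstyle\sum_\alpha\mathbb E|\delta(v,J_\alpha v)v|^2.
\end{equation}

By \eqref{led}, $|R|=|R_0|$, so $\la R_0,R-R_0\ra=-\epsilon^2/2$. The Bochner formula for Einstein metrics now reads $|\nabla R|^2=2\lambda|R|^2-\la Q(R,R),R\ra$. Here $Q$ is Hamilton's quadratic term, and $\la Q(\cdot,\cdot),\cdot\ra$ is symmetric. We have $Q(R_0,R_0)=2\lambda R_0$ and $Q(R_0,\delta)=2\lambda\delta-\frac12\mathcal C\delta$, where $\mathcal C$ is the curvature term in the Lichnerowicz Laplacian of $R_0$. Thus
\begin{equation}\label{D2}
\mathcal D=\tfrac32\la\mathcal C\delta,\delta\ra-3\lambda .
\end{equation}
The operator $\mathcal C$ is the Casimir operator of the isotropy group.

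Let $k=1$. On the $U(l)$-module of highest weight $\mu$,
$$\mathcal C=2\textstyle\sum\mu_i(\mu_i+l+1-2i)+2(\sum\mu_i)^2.$$
On curvature tensors its maximum is $4n+32$, attained at $\mu=(2,2,0,\dots)$. So $\mathcal D\leq3n+42$.

Write $v=u+\bar u$ with $u$ of type $(1,0)$. Since $\delta(u,\bar u,u,\bar u)=0$, only the components $T_{abc\bar d}$ of type $(3,1)$ and their conjugates contribute to $\delta(v,Jv)v$. They are trace free, because $\delta$ is Ricci flat and normal to the tangent space $\Lambda^{2,0}$ of the orbit. By the Bianchi identity, symmetrizing in $a,c$ multiplies $|T|^2$ by $\frac34$. Hence
$$\mathbb E|\delta(v,Jv)v|^2=8\textstyle\sum_b\mathbb E|T_{abc\bar d}u^au^c\bar u^d|^2=12|T|^2\leq\tfrac32,$$
as $8|T|^2\leq|\delta|^2$. Now \eqref{D1} gives $\mathcal D\geq8n+16$, a contradiction for $n\geq6$.

Let $k=3$, and write $\mathbb C^n=H\otimes E$ with $\dim H=2$. By Zariski density, $\delta$ vanishes on $H\otimes E'$ for every plane $E'\subset E$. So it involves only Young diagrams for $E$ with more than two rows:
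$$\delta\in(S^2H\otimes S_{(2,1,1)}E)\oplus\Lambda^4E.$$
On the product of $S^jH$ with the $Sp(l)$-module of weight $\mu$, we have $\mathcal C=2j(j+2)+2\sum\mu_i(\mu_i+2l+2-2i)$. Here this is at most $4n+16$, so $\mathcal D\leq3n$.

The module $S_{(2,1,1)}E$ contains $\Lambda^2_0E$ once and has no trivial summand. The summand $S^2H\otimes\Lambda_0^2E$ is tangent to the orbit. So the $(3,1)$ part of $\delta$ is again trace free for each $J_\alpha$. Then \eqref{D1} gives $\mathcal D\geq8n-16$, a contradiction.
\end{proof}

By (c) and connectedness, the curvature of $M$ lies in the orbit at every point. Then $K'=0$ by \eqref{led}, and $M$ is symmetric.

\section{\bf The proof of proposition 2: Part II}

In the remaining cases $k\geq3$, $k\neq4$ and $m\geq4k-4$. Put $\varepsilon=-J_1J_2J_3$, and let $\vv^\pm$ be its eigenspaces, of dimensions $m_\pm$. Thus $J_1J_2=\pm J_3$ on $\vv^\pm$. If $k=3$ then $m_\pm\geq4$. If $k\geq5$ then $J_4$ exchanges $\vv^\pm$, so $m_\pm=m/2$.

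Let $\kk$ be the algebra of skew derivations of $\mathfrak s$. Its elements acting trivially on $\zz$ form the commutant $\cc$ of the $J_\alpha$ in $\mathfrak{so}(\vv)$. An element acting by $Z_\alpha\mapsto\sum f_{\beta\alpha}Z_\beta$ acts on $\vv$ as $\frac12\sum_{\alpha<\beta}f_{\beta\alpha}J_\alpha J_\beta$ modulo $\cc$.

Choose an analytic $\kk$-valued connection form $\kappa$ on $U$, with curvature $\Omega$; initially $\kappa=0$. Write the Levi-Civita form in our frame as $\kappa+\Xi$, where $\Xi=\Gamma+\tau$. Then
\begin{equation}\label{R}
R(X,Y)=\Omega(X,Y)+(\nabla^\kappa_X\tau)_Y-(\nabla^\kappa_Y\tau)_X+[\Xi_X,\Xi_Y]-\Xi_{\Xi_XY-\Xi_YX}.
\end{equation}

\begin{claim}
Let $w>0$. If $\tau,\Omega=O(\rho^w)$, then rotating the frame and changing $\kappa$ makes them $o(\rho^w)$.
\end{claim}

Claim 3 implies proposition 2. Indeed, by induction on $w\in\frac1q\mathbb N$, each scalar curvature invariant agrees with that of the model to infinite order at $\rho=0$. By analyticity it is constant. A manifold with constant scalar curvature invariants is locally homogeneous [11], and $M$ is complete and simply connected.

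We now let $\tau$, $\Omega$ and $T$ denote the coefficients of $\rho^w$ in $\tau$, $\Omega$ and $R$. All choices below are linear in them, hence analytic in $\xi$. As $\Omega$ comes from $U$, $\Omega(X,Y)$ vanishes unless $X,Y\in\vv\oplus\zz$ and $\lambda_X+\lambda_Y=w$. With $c(X,Y)=\tau_XY-\tau_YX$, \eqref{R} gives
\begin{equation}\label{T}
\begin{aligned}
T(X,Y)={}&\Omega(X,Y)+w\la A,X\ra\tau_Y-w\la A,Y\ra\tau_X\\
&+[\Gamma_X,\tau_Y]+[\tau_X,\Gamma_Y]-\tau_{[X,Y]}-\Gamma_{c(X,Y)} .
\end{aligned}
\end{equation}
This is a Ricci flat algebraic curvature tensor. Rotating the frame by $\exp(\rho^w\phi)$ adds to $\tau_X$ the term
\begin{equation}\label{rot}
w\la A,X\ra\phi+[\Gamma_X,\phi]+\Gamma_{\phi X}.
\end{equation}

We use \eqref{rot} to make $\tau_A=0$. There are two possible obstructions. The first is the $\vv$-component of $\tau_AA$ for $w=1$. It vanishes because the geodesic field $A$ is not moved before that stage. The second is its $\zz$-component for $w=2$. This vanishes by $ddA^\flat(A,x,y)=0$. Put $BX=\tau_XA$. Then
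\begin{equation}\label{TA}
T(A,X)=(w-\lambda_X)\tau_X+\Gamma_{BX},\quad\la T(A,X)A,Y\ra=(w-\lambda_X-\lambda_Y)\la BX,Y\ra.
\end{equation}
Apply lemma 1 to $v=A$. The operator $T_A=T(A,\cdot)A$ has zero $\zz$-block, and
\begin{equation}\label{vert}
w^2|T_A|^2=16\,|T_A|_\vv|^2 .
\end{equation}

The automorphism equal to $-1$ on $\vv$ and to $1$ elsewhere splits $(\tau,\Omega)$ into even and odd parts.

\begin{lemma}
A rotation fixing $A$ removes $(\tau,\Omega)$ if $w\neq1,2$. It removes the even part if $w=1$, and the odd part if $w=2$.
\end{lemma}
\begin{proof}
The tensor $c$ determines $\tau$. Replace the frame by its image under $1+\rho^wF$, where $F\in\mathfrak{gl}(\vv\oplus\zz)$. This changes $c(A,\cdot)=-B$ by $wF+[\Lambda,F]$. In the stated cases a unique $F$ makes $c(A,\cdot)=0$.

The Bianchi identity with one argument $A$ then shows that the new $\la c(X,Y),X'\ra$ vanishes unless $\lambda_X+\lambda_Y-\lambda_{X'}=w$. Such components are odd for $w=1$ and even for $w=2$. So only $w=3,4$ need attention.

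Let $\Phi$ be $\Omega$ or the $A$-component of $c$; both are closed. For $w=4$, closedness gives $\Phi([x,y],Z)=0$. For $w=3$ it gives $\sum_{\rm cyc}\Phi([x,y],z)=0$. Given $z$ and $Z$, choose $x\neq0$ so that $x$ and $y=J_Zx$ commute with $z$. This is possible since $m>2k$, and it gives $\Phi(Z,z)=0$. The Bianchi identity for $(x,y,Z)$ now gives $c([x,y],Z)=0$. So the new $(c,\Omega)$ vanishes.

Thus, up to a rotation, the original data come from varying the model metric to
$$dt^2+e^{t\Lambda}(1+e^{-wt}a)e^{t\Lambda},$$
with $a=\pm(F+F^T)$ left invariant. If $w>4$, then \eqref{vert} and \eqref{TA} give $B=0$, so $F=0$.

If $w\leq4$, we use the Einstein equations. For the shape operator $\mathcal U$ they are $\operatorname{Ric}(g_t)=\mathcal U'+(\tr\mathcal U)\mathcal U-\lambda$ and $\tr(\mathcal U'+\mathcal U^2)=\lambda$. Linearizing gives $2\tr\Lambda a=w\tr a$ and
$$2\tr(a\,\delta\!\operatorname{Ric})=w(w-h)|a|^2-|[\Lambda,a]|^2-\tfrac12w^2(\tr a)^2 .$$
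The scalar curvature of the metric $e^{sa}$ on the nilpotent group is minus a positive combination of exponentials in $s$. It is therefore concave, so the left side is nonnegative. Since $w<h$, we get $a=0$.
\end{proof}

\section{\bf The proof of proposition 2: Part III}

This section treats $w=2$. By lemma 5 the data are even, and by \eqref{TA} we have $B\zz=0$. Changing $\kappa$ makes $\tau_Z=C_Z\in\mathfrak{so}(\vv)$. Write $\tau_xZ_a=b_ax$, so that $b_0=B$, and put $b_\alpha=J_\alpha B+p_\alpha$. From \eqref{T},
\begin{equation}\label{T2}
\begin{gathered}
T(A,Z)=0,\qquad T(A,x)Z=p_Zx,\qquad T(Z,Z')|_\vv=[C_{Z'},J_Z]-[C_Z,J_{Z'}],\\
T(Z,x)Z'=-(J_Zp_{Z'}+J_{Z'}p_Z+[C_Z,J_{Z'}])x .
\end{gathered}
\end{equation}
Write $(x\wedge y)z=\la y,z\ra x-\la x,z\ra y$. The restriction of $T$ to $\vv$ is
\begin{equation}\label{S}
\begin{aligned}
S(x,y)={}&\Omega(x,y)+\textstyle\sum_a(\gamma_ax\wedge b_ay+b_ax\wedge\gamma_ay)\\
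&-2\textstyle\sum_\alpha\omega_\alpha(x,y)C_\alpha-\sum_\alpha\la(b_\alpha-b_\alpha^T)x,y\ra J_\alpha .
\end{aligned}
\end{equation}

The symmetries of $T$ show that $p_Z$ is symmetric and that $\{J_Z,p_Z\}+[C_Z,J_Z]=0$. The first summand commutes with $J_Z$ and the second anticommutes with it, so both vanish.

Decompose $\operatorname{End}\vv$ by the signs $\chi_\alpha$ in $J_\alpha XJ_\alpha^{-1}=\chi_\alpha X$. Each $J_\alpha$ extends to an automorphism of $\mathfrak s$, so we may treat one $\chi$ at a time. Let $j$ and $l=k-j$ be the numbers of plus and minus signs in $\chi$. Polarizing the last two identities gives symmetric matrices $P,E$ of type $\chi$ such that
$$P_\alpha:=J_\alpha p_\alpha=\tfrac12(1-\chi_\alpha)P,\qquad E_\alpha:=J_\alpha C_\alpha=\tfrac12(1+\chi_\alpha)E.$$
We set $P=0$ if $l=0$, and $E=0$ if $j=0$. Comparing $\la T(x,y)Z_\alpha,Z_\beta\ra$ with \eqref{T2} gives $[\Omega(x,y),J_\alpha]=\sum_{\beta\neq\alpha}\la F_{\beta\alpha}x,y\ra J_\beta$, where
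\begin{equation}\label{F}
F_{\beta\alpha}=2J_\alpha J_\beta\bigl((1+\chi_\alpha)E_\beta+B+\chi_\alpha\chi_\beta B^T-(1-\chi_\beta)P_\alpha\bigr).
\end{equation}

Let $J=J_1$, and let $B_s,B_a$ be the symmetric and skew parts of $B$. For an orthonormal basis $e_i$ of $\vv$, define
$$\ric x=\textstyle\sum S(x,e_i)e_i,\qquad\ric^*x=-\sum JS(x,e_i)Je_i.$$

\begin{lemma}
Put $\Pi=\frac14(m_+-m_-)J_1F_{32}$, which is zero unless $k=3$. If $\chi_1=1$, then
$$\ric^*=(m+6-2k)B_s+2lP-(\tr E)I+\Pi,\qquad\ric-\ric^*=-8(j-1)E.$$
If $\chi_1=-1$, then $\ric^*=(m+6-2k)B_a+\Pi$ and
$$\ric-\ric^*=(m+6l-8)P+2(j-l+1)(3B_s-B_a)+\Pi',$$
where $\Pi'=\sum_{\beta\geq2}\bigl(\tr(J_\beta B)J_\beta-\tr(J_1J_\beta B)J_1J_\beta\bigr)$.
\end{lemma}
\begin{proof}
By the Bianchi identity, $\la\ric^*x,y\ra=-\frac12\tr(J^TS(x,Jy))$. The four terms of \eqref{S} contribute to $\ric^*$, in order,
$$\Pi,\quad(3-k)(B+\chi_1B^T)+(1+\chi_1)lP,\quad-(\tr E)I,\quad\tfrac m2(B+\chi_1B^T).$$
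Next, $(\ric-\ric^*)x=\sum J[S(x,e_i),J]e_i$. With sums over $\beta\geq2$, the four terms contribute
\begin{gather*}
\textstyle\sum J_1J_\beta F_{\beta1},\qquad(m-2)P_1+(1-\chi_1)\sum(\chi_\beta B+P_\beta)+\Pi',\\
\textstyle-2(1+\chi_1)\sum E_\beta,\qquad2\sum(B+\chi_\beta B^T).
\end{gather*}
Adding them proves the lemma.
\end{proof}

Since $T$ is Ricci flat, $\ric=-2lP$. By lemma 1, $\la S(JV,V)V,JV\ra=0$ for all $V$. Taking the Laplacian in $V$ gives $\ric+3\ric^*=0$ when $\chi_1=1$. Any index may play the role of $1$. So lemma 6 yields
\begin{align}
&lP=3(j-1)E,\quad3(m+6-2k)B_s+4lP+3\Pi=0&&(\chi_1=1),\label{plus}\\
&(m+8l-8)P+6(j-l+1)B_s=0&&(\chi_1=-1),\label{sym}\\
&(m+4-4j)B_a+\Pi+\Pi'=0&&(\chi_1=-1).\label{skew}
\end{align}
Here we used $\tr E=0$, which follows from the first equation for $l=0$. We distinguish four cases.

\emph{Case 1: $k\geq5$ and $j,l\geq1$.} We have $(m+6-2k)(m+8l-8)>8l(j-l+1)$. Hence $B_s=P=(j-1)E=0$. Also $m+4-4j>0$, and the terms $J_1J_\beta$ in $\Pi'$ pair nonnegatively with $B_a$. So \eqref{skew} gives $B_a\in\operatorname{span}J_\alpha$.

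\emph{Case 2: $k=3$ and $j,l\geq1$.} Put $d=m_+-m_-$, so that $|d|<m$. If $l=2$, then \eqref{plus} gives $P=0$ and $(m-d\varepsilon)B_s=0$. Taking $\chi_3=1$, \eqref{skew} becomes
$$(m-d\varepsilon)B+\tr(J_3B)J_3-\tr(\varepsilon J_3B)\varepsilon J_3=0.$$
Its solutions are the multiples of $J_3$. If $l=1$, the equations are
$$P=3E,\quad3(mB_s-d\varepsilon B_a)=-4P,\quad mP=-12B_s,\quad(m-4)B_a=d\varepsilon(E+B_s).$$
They give $(m_+m_--4)P=0$, so all four matrices vanish.

\emph{Case 3: $l=0$.} By \eqref{plus}, $E=0$ and $B_s=0$; for $k=3$ the coefficient of $B_s$ is again $m-d\varepsilon$. So $B$ and $\Omega(x,y)$ lie in $\cc$. Sum $S(x,e_i)e_i$ over a basis of $\vv^\mp$, with $x\in\vv^\pm$. The result is $(m_\mp+2k-6)Bx$. This partial Ricci contraction is symmetric, so $B=0$.

\emph{Case 4: $j=0$.} For $k\geq5$, \eqref{skew} gives $B_a=0$. The Bianchi identity for \eqref{S} reads
$$\textstyle\sum_{\rm cyc}\bigl(\Omega(x,y)z+2\la B_ax,y\ra z+2\sum_\alpha\omega_\alpha(x,y)J_\alpha(B-P)z\bigr)=0 .$$
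Take $z\in\vv^\pm$, $x=e_i$ and $y=J_1e_i$. Sum over a basis of $\vv^\pm$ and project to $\vv^\mp$. The last term gives $2(m_\pm+2)J_1(B-P)z$. By \eqref{F}, the first gives $-4(k-3)J_1(B-P)z$. No traces occur in it, since for $k\geq5$ no product of at most four $J_\alpha$ anticommutes with all of them. As $m_\pm+8-2k>0$, we get $B=P$. Then \eqref{sym} gives $P=0$.

Altogether $B\in\operatorname{span}J_\alpha$, $p=0$ and $C_Z\in\cc$. The rotation $\phi=\Gamma_Z$ preserves $\tau_A=0$ and adds $2J_Z$ to $B$. So we may assume $B=0$. Now $S$ takes values in $\cc$. It is thus a K\"ahler curvature tensor with zero holomorphic sectional curvature, and it vanishes. Hence $\Omega=2\sum\omega_\alpha C_\alpha$, and absorbing $C$ into $\kappa$ removes both $\tau$ and $\Omega$.

\section{\bf The proof of proposition 2: Part IV}

It remains to treat $w=1$. Here the linear equations do not suffice, and we pass to twice the order.

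The data are odd, and $B=0$ by \eqref{vert} and \eqref{TA}. So $T(A,x)=0$ and $T(A,Z)=-\tau_Z$. The Bianchi identity for $(A,Z,Z')$ gives $\tau_ZZ'=\tau_{Z'}Z$. By lemma 1, $T$ vanishes on the plane spanned by $A+V$ and $Z+J_ZV$. The term linear in $V$ gives $\tau_ZZ=0$. Hence $\tau_Z=0$.

Changing $\kappa$ makes $\tau_x\in\mathfrak{so}(\vv)$. Then
$$T(Z,x)=D^Z_x:=[\tau_x,J_Z],\qquad\textstyle\sum_{\rm cyc}\la D^Z_xy,z\ra=0.$$
As for almost K\"ahler structures, the cyclic identity implies, for unit $Z$,
\begin{equation}\label{qk}
D^Z_{J_Zx}=D^Z_xJ_Z=-J_ZD^Z_x .
\end{equation}
We must show that $D=0$ after a rotation. Then $\tau$ has values in $\cc$ and can be absorbed into $\kappa$.

For $x,z\in\vv^+$, let $\sigma(x,z)$ be the $\vv^-$-component of $\tau_xz$. Everything said about $\vv^+$ applies also to $\vv^-$, with $-J_3$ in place of $J_3$. The first part of the next claim is Hitchin's lemma [7].

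\begin{claim}
For $\alpha\leq3$ and $x,z\in\vv^+$, we have $D^\alpha_xz\in\vv^-$ and $\sigma(J_\alpha x,z)=-J_\alpha\sigma(x,z)$.
\end{claim}
\begin{proof}
Put $(I_\alpha\tau)_x=J_\alpha\tau_{J_\alpha x}$. These are commuting involutions, and $(I_1I_2I_3\tau)_x=-\varepsilon\tau_{\varepsilon x}$. Decompose the values of $\tau$ by the signs $(\chi_1,\chi_2,\chi_3)$. The map $I_\alpha$ reverses the two signs other than $\chi_\alpha$. By \eqref{qk}, it fixes the sum of the components with $\chi_\alpha=-1$.

So $I_1I_2I_3$ fixes each component with two minus signs. For $x\in\vv^+$ these components therefore vanish on $\vv^+$, which proves the first statement. The part anticommuting with $\varepsilon$ is $1+I_1+I_2+I_3$ applied to the component $(-,-,-)$. On $\sigma$ we have $I_1I_2I_3=1$, so $I_\alpha\sigma=\sigma$.
\end{proof}

Rotate by $\phi=\Gamma_u$ with $u\in\vv$, and renormalize $\kappa$. By \eqref{rot} this adds to $\tau_x$ the term
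$$\textstyle\sum_a\gamma_au\wedge\gamma_ax-\sum_\alpha\la J_\alpha u,x\ra J_\alpha+\sum_{\alpha<\beta}\la J_\alpha J_\beta u,x\ra J_\alpha J_\beta .$$
It changes $\tr\sigma=\sum\sigma(e_i,e_i)$ by $m_+-k+3$ times the $\vv^-$-component of $u$. So we can arrange $\tr\sigma=0$ for both $\vv^+$ and $\vv^-$.

Further rotations of orders in $(1,2]$ make $\tau_A=o(\rho^2)$, as in section 6. Lemma 1 for $v=A$ again gives $B\zz=0$ in the even part of the $\rho^2$ coefficient. We describe this part by $B,p,C$ as in section 7. By \eqref{R}, formulas \eqref{T2} and \eqref{F} remain valid, while \eqref{S} acquires the extra term
\begin{equation}\label{extra}
\tau'_{x,y}-\tau'_{y,x}+[\tau_x,\tau_y]-\tau_{c(x,y)} .
\end{equation}
Here $\tau$ is still the coefficient of $\rho$, and $\tau'_x$ is the $\rho^2$ coefficient of $\nabla^\kappa_x(\rho\tau)$. It satisfies the same cyclic identity as $\tau$, hence also \eqref{qk} and claim 4. Apart from the terms in $\tau'$, the commutator of \eqref{extra} with $J_\alpha$ is $(\tau_x\cdot D^\alpha)_y-(\tau_y\cdot D^\alpha)_x$.

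Let $H_\alpha(V)=-\la S(J_\alpha V,V)V,J_\alpha V\ra$. For unit $V$ this is the $\rho^2$ coefficient of $\la K_VJ_\alpha V,J_\alpha V\ra$.

\begin{lemma}
$H_\alpha(V)=-\frac13|D^\alpha_VV|^2$ for every $\alpha$.
\end{lemma}
\begin{proof}
Let $|V|=1$. The only terms of order $\rho$ in $K_V$ are $\la K_VZ,y\ra=-\rho\la D^Z_VV,y\ra$ and their transposes. So lemma 1 gives the identity summed over $\alpha$. It suffices to prove the inequality $\leq$ for each $\alpha$.

Write $D_V^\alpha V=J_ZV+y$, with $y$ orthogonal to all $\gamma_aV$. Polarizing $\la D^Z_VV,J_ZV\ra=0$ gives $K_VJ_\alpha V=4J_\alpha V+\rho Z+o(\rho)$. For $e=J_\alpha V+\rho Z/3$ we obtain
$$\la(4-K)e,e\ra=-\rho^2(H_\alpha+\tfrac13|Z|^2)+o(\rho^2).$$
Let $R^0$ be the model curvature. The coefficient of $\rho$ in $\nabla_VR$ is $\tau_V\cdot R^0+\Gamma_V\cdot T$. The two terms contribute $3|y|^2$ and $|y|^2$ to $\la K'e,y\ra$. Moreover $\la Ly,y\ra\to|y|^2$. Proposition 1(b) gives $-H_\alpha-\frac13|Z|^2\geq\frac13|y|^2$.
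\end{proof}

We now average over a Gaussian $V$, using $\mathbb EH_1=-\tr(\ric+3\ric^*)$. Put $g=-\tr J_\alpha C_\alpha$. This is minus the trace of the matrix $E$ with $l=0$, so it does not depend on $\alpha$.

\emph{The average over $\vv$.} By \eqref{qk}, $\sum D_{e_i}e_i=\sum D_{e_i}Je_i=0$, and likewise for $\tau'$. Let $\tau_x$ act on these two identities. We find that \eqref{extra} contributes
$$-\textstyle\sum\la D_{e_i}e_j,D_{e_j}e_i\ra=-\frac12|D|^2$$
to $\tr(\ric-\ric^*)$. By lemma 6 the other terms contribute $8(k-1)g$. The Einstein condition gives $\tr\ric=0$. The cyclic identity gives $\mathbb E|D_VV|^2=\frac32|D|^2$. So lemma 7 yields
\begin{equation}\label{one}
|D^\alpha|^2=24(k-1)g\qquad\text{for every }\alpha .
\end{equation}

\emph{The average over $\vv^+$.} The restriction of \eqref{S} to $\vv^+$ has the same form, with the three generators $J_1,J_2,J_3$ and $\varepsilon=1$. The computation of lemma 6 applies to it. Let $g_\pm=-\tr(J_\alpha C_\alpha|_{\vv^\pm})$ for $\alpha\leq3$. The linear terms give
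$$\tr\ric^*=2m_+g_+,\qquad\tr(\ric-\ric^*)=16g_+ .$$

Next consider \eqref{extra}. By claim 4, $\tau'$ does not contribute to the commutators on $\vv^+$. Put $d^\alpha(x,z)=D^\alpha_xz=\sigma(x,J_\alpha z)-J_\alpha\sigma(x,z)$ and $\tilde d(x,z)=d(z,x)$. The cyclic identity shows that $\Theta(x,y,z,z')=\la(\tau_x\cdot D)_yz,z'\ra$ equals
$$\la d(z,z')-d(z',z),\sigma(x,y)\ra+\la d(y,z'),\sigma(x,z)\ra-\la d(y,z),\sigma(x,z')\ra .$$
By \eqref{qk}, $\la Jd,\sigma\ra=\frac12|d|^2$ and $\la J\tilde d,\sigma\ra=\frac12\la d,\tilde d\ra$. Therefore
$$\textstyle\sum\Theta(e_i,e_j,e_j,Je_i)=\frac12|d|^2-\la d,\tilde d\ra,\qquad\sum\Theta(e_j,e_i,e_j,Je_i)=-\frac12|d|^2 .$$
So \eqref{extra} contributes $\la d,\tilde d\ra-|d|^2$ to $\tr(\ric-\ric^*)$.

On $\vv^+$ we have $2\tr(J_3^TX)=\tr(J_2^T[X,J_1])$. Thus the contribution of \eqref{extra} to $\tr\ric^*$ for $J_3$ is $-\frac12\sum\Theta^1(e_i,J_3e_i,e_j,J_2e_j)$. By claim 4 and $\tr\sigma=0$, this equals $a_3-a_2$, where $a_\alpha=\la J_\alpha\sigma(\cdot,J_\alpha\cdot),\sigma\ra$. The three cyclic contributions cancel.

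Finally $\mathbb E|d(V,V)|^2=|d|^2+\la d,\tilde d\ra$. Summing lemma 7 over $\alpha\leq3$ gives
\begin{equation}\label{two}
24(m_++2)g_+=\tfrac13\textstyle\sum_{\alpha\leq3}\bigl(2|d^\alpha|^2+|d^\alpha-\tilde d^\alpha|^2\bigr).
\end{equation}
Each summand is the squared norm of the part of $D^\alpha$ with two arguments in $\vv^+$ and one in $\vv^-$. Add \eqref{two} to the same identity for $\vv^-$, and use claim 4 and \eqref{one}. Since $g=g_++g_-$, we obtain
$$(m_+-k+3)g_++(m_--k+3)g_-=0 .$$
Both coefficients are positive, and $g_\pm\geq0$ by \eqref{two}. So $g=0$, and $D=0$ by \eqref{one}. This proves claim 3 and proposition 2. \qed

\section{\bf The proof of theorems 3 and 4}

Proposition 1 gives the first statement of theorem 4. If $m=0$, then $K=4$ by \eqref{led}. If $m>0$ and $n<6$, then $n=4$ and [15] applies. Otherwise theorem 4 follows from proposition 2 and theorem 2.

For theorem 3 we may assume, by theorem 1, that $M$ is noncompact, and also that it is nonflat with $m>0$. Then $m$ is a multiple of the dimension of an irreducible Clifford module. This dimension is $2,4,4,8,8,8,8,16$ for $k=1,\dots,8$, and it is multiplied by $16$ when $k$ increases by $8$. In particular $m\geq4k-4$ whenever $k\geq9$.

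If $n$ is even, then $k$ is odd. If $n\equiv1\pmod8$, then $8$ divides $k$. So the hypothesis of theorem 4 fails only for $(k,m)=(5,8),(7,8),(7,16),(8,16)$. These give $n=14,16,24,25$. \qed

\section{\bf An example}

Take $n=32$. The possible pairs with $m>0$ are $(k,m)=(1,30),(3,28),(7,24)$. For $k=3,7$ there are two irreducible Clifford modules, and the Damek--Ricci space depends on their unordered multiplicities [2]. Up to scaling, the harmonic manifolds of dimension $32$ are therefore exactly the following twelve:
\begin{itemize}
\item $\mathbb R^{32}$;
\item $S^{32}$, $\mathbb CP^{16}$, $\mathbb HP^8$ and their noncompact duals;
\item the three spaces with $k=3$ and multiplicities $(6,1),(5,2),(4,3)$;
\item the two spaces with $k=7$ and multiplicities $(3,0),(2,1)$.
\end{itemize}

\end{document}
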